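\documentclass{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\FF}{\mathbf F}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathbf T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\eop}{\quad$\blacksquare$\medskip}

\begin{document}

\begin{center}{\Large\bf The chaotic representation property for determinantal processes\\ with an application to the sine, Airy, Bessel,\\ and Ginibre processes}\end{center}
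\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The Fock space decompositions of Wiener and It\^o rest on independence. We ask when such a decomposition exists for a determinantal point process. Every Hermitian kernel gives an isometry of the $L^2$-space of the process into the neutral sector of a fermion Fock space. We say that the process has the chaotic representation property (CRP) if this isometry is onto, and we characterize the CRP for all locally trace class Hermitian kernels. For a real-analytic projection kernel on a connected manifold, the CRP holds if and only if the process is number rigid. The minors of one infinite random matrix then form an orthonormal basis of the $L^2$-space. This gives chaos decompositions for the sine, Airy, Bessel, and Ginibre processes. We also prove a dichotomy: for such a kernel, either the process is number rigid, or its conditional law in every bounded set is equivalent to the Poisson law.
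\end{abstract}

\section{Introduction}

Every square-integrable functional of a Gaussian or Poisson noise is a sum of orthogonal multiple integrals. This is the chaotic representation property (CRP). Its substitutes for a general L\'evy noise were found by It\^o \cite{Ito} and by Nualart and Schoutens \cite{NS}. Lytvynov \cite{L} developed them on manifolds and related them to orthogonal polynomials. In his treatment the linear functionals of the noise act in a Fock space as a Jacobi field \cite{Be}, that is, as commuting three-diagonal operators. The decisive step is that the vacuum is cyclic for these operators \cite[Lemma~3.3]{L}. As is stressed in \cite{L}, no such theory is available for a general random field. One is thus led to ask which strongly correlated noises have a Fock space decomposition.

Determinantal point processes are the first class to examine, since they come with a candidate for the Fock space. A Hermitian kernel $K$ defines a representation of the canonical anticommutation relations in a Fock space of particles and holes \cite{AW}. The particle densities in this representation form a Jacobi field, and their spectral measure in the vacuum is the determinantal measure $P$ with kernel $K$ \cite{L2,LM}. This identifies $L^2(P)$ with the cyclic subspace of the vacuum, but it does not say what that subspace is. It lies in the neutral sector, where particles and holes are equal in number. We say that $P$ has the CRP if the two coincide.

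In the theory of nonrelativistic current algebras, cyclicity of the ground state for the densities is commonly taken as a hypothesis, see \cite{Me}. The closest result to ours is due to Olshanski \cite{Ol}. He realized the neutral Fock representation in $L^2(P)$ for discrete orthogonal polynomial ensembles and for some of their limits, including the discrete sine process. In our terms, these lattice processes have the CRP. We know of no earlier general criterion.

The criterion turns out to involve a notion from a different line of research. Following Ghosh and Peres \cite{GP}, a point process is number rigid if the configuration outside a bounded set determines the number of points inside. The sine, Airy, Bessel, and Ginibre processes are number rigid \cite{Gh,B1,GP}. The Bergman process in the disc, in contrast, tolerates both insertion and deletion of points \cite{HS}. Quasi-invariance under diffeomorphisms and the equivalence classes of Palm measures have been studied for integrable kernels on the line \cite{B2} and for spaces of holomorphic functions \cite{OS,BQ,BFQ}. These works use the possibility of dividing out zeros of functions. Gibbs properties of kernels of norm less than one were studied in \cite{GY}.

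Our aims are to characterize the CRP for all determinantal processes with Hermitian kernels, to write down the resulting chaos expansion, and to show what it implies about rigidity and tolerance. The paper is arranged as follows.

In Section~2, we recall the Fock space and define the CRP. In Section~3, we condition the vacuum on the configuration outside a bounded set and show that the conditional state is quasi-free. This is a version, for states, of a theorem of Bufetov, Qiu, and Shamov \cite{BQS}.

In Section~4, we prove a zero--one law. For a projection kernel, the outside configuration either fixes the number of points, or allows it to change by any integer once the window is large enough.

Section~5 contains the main results. Theorem~\ref{crp} characterizes the CRP. For a projection, the CRP holds if and only if the process is number rigid and its points can be moved freely. Theorem~\ref{minors} gives an orthonormal basis of $L^2(P)$ which replaces products of Hermite or Charlier polynomials. Theorem~\ref{masa} shows that number rigidity alone is equivalent to the densities being a complete system of commuting observables. It follows that rigidity is stable under Hilbert--Schmidt perturbations, and that a Toeplitz index obstructs it.

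Finally, in Section~6, we show that for real-analytic kernels the points can always be moved freely. For such projections, in any dimension, the CRP is therefore equivalent to number rigidity, and its failure is equivalent to complete tolerance (Theorem~\ref{analytic}). Quasi-invariance and the classification of Palm measures follow without any division property. Our results do not decide which alternative holds for every given kernel. For example, we do not decide it for the free Fermi gas in $\R^d$, $d\ge2$.

\section{Determinantal processes and the fermion Fock space}

Let $X$ be a locally compact, second countable Hausdorff space, and let $\sigma\ne0$ be a Radon measure on $X$. Atoms are allowed. A Borel set is called bounded if its closure is compact. We fix bounded open sets $\Lambda_1\subset\Lambda_2\subset\cdots$ with union $X$. Put $H=L^2(X;\sigma)$ and $H_\Lambda=L^2(\Lambda;\sigma)$. Scalar products are linear in the second argument.

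Let $\Gamma$ be the space of locally finite subsets $\gamma$ of $X$, and let $N_\Lambda(\gamma)=|\gamma\cap\Lambda|$. For bounded $\Lambda$, let $\Gamma_\Lambda$ be the space of finite subsets of $\Lambda$. It carries the measure $\lambda_\Lambda$ which, on $n$-point sets, is the image of $\sigma^{\otimes n}/n!$ restricted to tuples of distinct points. If $\sigma$ is non-atomic, $\lambda_\Lambda$ is a multiple of the Poisson measure.

Throughout, $K$ is an operator in $H$ such that $0\le K\le1$ and $K_\Lambda:=\chi_\Lambda K\chi_\Lambda$ is of trace class for each bounded $\Lambda$. We denote by $P=P_K$ the determinantal measure on $\Gamma$ with correlation functions $\det[K(x_i,x_j)]$, see \cite{So}, and by $\Ex$ the corresponding expectation.

Let $\F(\mathcal H)$ be the antisymmetric Fock space over $\mathcal H$, and let $\F_\Lambda=\F(H_\Lambda)$. We fix a Borel linear order on $X$ and identify $\F_\Lambda$ with $L^2(\Gamma_\Lambda;\lambda_\Lambda)$ by
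$$(f_1\wedge\dots\wedge f_n)(\{x_1<\dots<x_n\})=\det[f_i(x_j)].$$
Let $a^+(f)$, $a(f)$, and $N$ be the creation, annihilation, and number operators. An operator in $\F_\Lambda$ is gauge invariant if it commutes with $N$. For disjoint bounded $\Lambda$ and $B$, the exterior product identifies $\F_\Lambda\otimes\F_B$ with $\F_{\Lambda\cup B}$. Then $a(f)$, $f\in H_\Lambda$, acts in the first factor, and multiplication by a function of $\gamma\cap B$ acts in the second.

A density matrix $R$ is quasi-free with symbol $C$ if
\begin{equation}\label{wick}
\tr\big(R\,a^+(f_1)\dotsm a^+(f_m)a(g_n)\dotsm a(g_1)\big)=\delta_{mn}\det[\la g_i,Cf_j\ra].
\end{equation}
Since the operators $a(f)$ are bounded, the quasi-free density matrices form a closed set in the trace norm. Let $C=\sum_j\kappa_j|\varphi_j\ra\la\varphi_j|$ be of trace class, with $0<\kappa_j\le1$ and orthonormal $\varphi_j$. The unique density matrix satisfying \eqref{wick} is then
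\begin{equation}\label{mix}
R(C)=\sum_Jp_J|\varphi_J\ra\la\varphi_J|,\qquad \varphi_J=\bigwedge_{j\in J}\varphi_j,\quad p_J=\prod_{j\in J}\kappa_j\prod_{j\notin J}(1-\kappa_j),
\end{equation}
where $J$ runs over finite sets. The measure $\sum_Jp_J|\varphi_J|^2\lambda_\Lambda$ is determinantal with kernel $C$, see \cite{HKPV}.

We now recall the representation of Araki and Wyss \cite{AW}. Let $H_+$ and $H_-$ be the closures of $\ran(1-K)$ and $\ran K$, and let $\overline{H_-}$ be the conjugate space. Put $\FF=\F(H_+\oplus\overline{H_-})$. Let $\Omega$ be its vacuum, and let $b$ and $c$ be the annihilation operators of the two summands. The operators
$$a(f)=b\big(\sqrt{1-K}f\big)+c^+\big(\overline{\sqrt Kf}\big),\qquad f\in H,$$
satisfy the canonical anticommutation relations. The vector $\Omega$ is cyclic for them, and its state satisfies \eqref{wick} with $C=K$. If $K$ is a projection, the representation is irreducible. The charge $Q$ is the number of $b$-particles minus the number of $c$-particles. Its eigenspaces are denoted by $\FF_q$, $q\in\Z$. In particular,
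\begin{equation}\label{neutral}
\FF_0=\bigoplus_{n=0}^\infty\big(\wedge^nH_+\big)\otimes\big(\wedge^n\overline{H_-}\big).
\end{equation}

By \eqref{mix}, the operators $a(f)$, $f\in H_{\Lambda_m}$, act on the cyclic subspace which they generate from $\Omega$ as a multiple of their representation in $\F_{\Lambda_m}$. These subspaces increase and have dense union. Hence, for every bounded $\Lambda$, there is a normal unital $*$-homomorphism $\pi_\Lambda:B(\F_\Lambda)\to B(\FF)$ sending $a(f)$ to $a(f)$. These maps are compatible, and
$$e^{itQ}\pi_\Lambda(A)e^{-itQ}=\pi_\Lambda(e^{itN}Ae^{-itN}).$$
Averaging over $t$, we see that the vectors $\pi_\Lambda(A)\Omega$, with $\Lambda$ bounded and $A$ gauge invariant, are dense in $\FF_0$.

The images of the multiplication operators in the spaces $\F_\Lambda$ define a projection-valued measure $E$ on $\Gamma$. We write $\widehat F=\int F\,dE$. The measure $E$ commutes with $Q$. If $G$ depends only on $\gamma\setminus\Lambda$, then $\widehat G$ commutes with the range of $\pi_\Lambda$. By \eqref{mix}, $\la\Omega,E(\cdot)\Omega\ra=P$. We thus have an isometry
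$$\U:L^2(\Gamma;P)\to\FF_0,\qquad \U F=\widehat F\Omega.$$

\begin{definition}\rm The measure $P_K$ has the CRP if $\U$ is onto $\FF_0$.\end{definition}

\begin{remark}\rm
For a bounded function $\varphi$ supported in a bounded set $\Lambda$, the linear statistic $\sum_{x\in\gamma}\varphi(x)$ acts as $\sum_ka^+(\varphi e_k)a(e_k)$, where $(e_k)$ is an orthonormal basis of $H_\Lambda$. This operator is three-diagonal with respect to \eqref{neutral}. These operators form the Jacobi field mentioned in the Introduction.
\end{remark}

\section{Conditional states}

For a bounded set $\Lambda$, we write $\xi=\gamma\cap\Lambda$ and $\eta=\gamma\setminus\Lambda$.

\begin{lemma}\label{cond}
There is a measurable family of density matrices $R_\eta$ in $\F_\Lambda$ such that
\begin{equation}\label{R}
\la\Omega,\pi_\Lambda(A)\widehat G\Omega\ra=\Ex\big[\tr(R_\eta A)\,G(\eta)\big]
\end{equation}
for all $A\in B(\F_\Lambda)$ and all bounded Borel functions $G$ of $\eta$. Almost surely, $R_\eta=R(C_\eta)$ with a trace class symbol $C_\eta$. Furthermore, $\Ex\,C_\eta=K_\Lambda$.
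\end{lemma}

\pf For $G=\chi_W$, the left-hand side of \eqref{R} is a positive normal functional of $A$ with norm $P(\eta\in W)$. This gives a measure with values in the trace class. The trace class is a separable dual space, so it has the Radon--Nikodym property, and $R_\eta$ exists.

Let $B$ be bounded and disjoint from $\Lambda$. View $\F_{\Lambda\cup B}$ as $L^2(\Gamma_B;\F_\Lambda)$. For a trace class operator $Y$ in this space, define a trace class valued function $Y^\flat$ by
$$\tr\big(Y(A\otimes G)\big)=\int\tr\big(Y^\flat(\zeta)A\big)G(\zeta)\,\lambda_B(d\zeta).$$
If $Y=|\Psi\ra\la\Psi'|$, then $Y^\flat(\zeta)=|\Psi(\zeta)\ra\la\Psi'(\zeta)|$. Hence $Y\mapsto Y^\flat$ is a contraction into $L^1$. We claim that, for $Y=R(C)$, the operator $Y^\flat(\zeta)$ is almost everywhere a nonnegative multiple of a quasi-free density matrix.

First let $C$ have finite rank $r$. Put
$$w_j=\sqrt{\kappa_j}\,\varphi_j\oplus\sqrt{1-\kappa_j}\,e_j\in H_{\Lambda\cup B}\oplus\C^r,$$
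where $(e_j)$ is the standard basis. The state $R(C)$ is the restriction of the vector state of $\Psi=w_1\wedge\dots\wedge w_r$. Regard $\Psi$ as an element of $L^2(\Gamma_B;\F(H_\Lambda\oplus\C^r))$. By the Laplace expansion, $\Psi(\{y_1,\dots,y_k\})$ is obtained, up to sign, in two steps. One contracts $\Psi$ with the linear functionals $w_j\mapsto w_j(y_i)$, and then applies the exterior power of the projection onto $H_\Lambda\oplus\C^r$. Both steps preserve decomposable vectors. A decomposable unit vector defines a quasi-free state, and so does its restriction to $H_\Lambda$. This proves the claim for finite rank.

For general $C$, the density matrices of the spectral truncations of $C$ converge to $R(C)$ in the trace norm, by \eqref{mix}. The claim follows by passing to an almost everywhere convergent subsequence.

Now take $C=K_{\Lambda\cup B}$. Then $\Ex(R_\eta\mid\gamma\cap B)$ is the normalization of $Y^\flat(\gamma\cap B)$, so it is quasi-free. As $B=\Lambda_m\setminus\Lambda$ increases, these conditional expectations converge to $R_\eta$ almost surely in the trace norm, by the martingale convergence theorem. Hence $R_\eta$ is quasi-free. Taking $A=a^+(f)a(g)$ in \eqref{R} gives $\Ex\,C_\eta=K_\Lambda$. In particular, $\tr C_\eta<\infty$ almost surely.\eop

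Thus, the conditional law of $\xi$ given $\eta$ has the density
\begin{equation}\label{dens}
r_\eta=\sum_Jp_J|\varphi_J|^2
\end{equation}
with respect to $\lambda_\Lambda$, where $p_J$ and $\varphi_J$ are built from $C_\eta$. Let $S_\Lambda(\eta)$ be the set of values which $N_\Lambda$ takes with positive conditional probability. By \eqref{mix}, it is an interval of integers. Its cardinality is one more than the number of eigenvalues of $C_\eta$ in $(0,1)$, counted with multiplicity.

\begin{definition}\label{defs}\rm We call $P$ {\it rigid}, {\it mobile}, or {\it tolerant\/} if, for each bounded $\Lambda$ and almost every $\eta$, the corresponding condition holds:
\begin{itemize}
\item rigid: $|S_\Lambda(\eta)|=1$;
\item mobile: $r_\eta>0$ $\lambda_\Lambda$-a.e.\ on $\{\xi:|\xi|\in S_\Lambda(\eta)\}$;
\item tolerant: $r_\eta>0$ $\lambda_\Lambda$-a.e.\ on $\Gamma_\Lambda$.
\end{itemize}
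\end{definition}

Rigidity is the number rigidity of \cite{GP}. Mobility says that nothing other than the number of points is constrained. Put
$$I_\Lambda(\gamma)=S_\Lambda(\gamma\setminus\Lambda)-N_\Lambda(\gamma).$$
This is the set of admissible changes of the number of points. Almost surely it is an interval containing $0$.

\begin{lemma}\label{mono}
Let $\Lambda\subset\Lambda'$ be bounded. Then $I_\Lambda\subset I_{\Lambda'}$ almost surely. If the mobility condition holds for $\Lambda'$, then almost surely $r_\eta(\xi')>0$ for $\lambda_\Lambda$-a.e.\ $\xi'$ with $|\xi'|-N_\Lambda(\gamma)\in I_{\Lambda'}(\gamma)$. In particular, the mobility condition then holds for $\Lambda$.
\end{lemma}

\pf Let $r'$ be the conditional density in $\Lambda'$, and let $\zeta=\gamma\cap(\Lambda'\setminus\Lambda)$. Since $\lambda_{\Lambda'}=\lambda_\Lambda\otimes\lambda_{\Lambda'\setminus\Lambda}$, the function $r_\eta$ is the normalization of $r'(\cdot\cup\zeta)$. The function $r'$ vanishes almost everywhere on the levels outside $S_{\Lambda'}$. Under mobility, it is positive almost everywhere on the other levels. Apply Fubini's theorem.\eop

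The next fact is due to Ghosh and Krishnapur \cite{GK}. In the present setting it has a short proof.

\begin{lemma}\label{proj} If $P_K$ is rigid, then $K$ is a projection.\end{lemma}

\pf For $g\in\ran K(1-K)$, put $\tilde a(g)=b(\sqrt Kg)-c^+(\overline{\sqrt{1-K}g})$. This operator anticommutes with all $a(f)$ and $a^+(f)$, so it commutes with $E$. Let $S_\Lambda(\eta)=\{n(\eta)\}$ and $Z=N_\Lambda-n(\eta)$. The vectors $\Omega$ and $\tilde a(g)\Omega$ lie in the range of $E(Z=0)$. For $f\in H_\Lambda$, the operator $a^+(f)$ maps this range into that of $E(Z=1)$. Therefore
$$0=\la\Omega,a^+(f)\tilde a(g)\Omega\ra=-\la g,\sqrt{K(1-K)}f\ra.$$
Since $\Lambda$, $f$, and $g$ are arbitrary, $K(1-K)=0$.\eop

\section{Rigidity and tolerance}

In this section we assume that
\begin{equation}\label{zeroinf}
\tr K(1-K)\in\{0,\infty\}.
\end{equation}
This holds for all projections and for all translation invariant kernels on $\R^d$ or $\Z^d$.

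A function on $\Gamma$ will be called exchangeable if, for each $m$, it is a Borel function of $(N_{\Lambda_m},\gamma\setminus\Lambda_m)$. The factoriality statement behind the following lemma is known, see \cite{Ba,SV}. We include a proof.

\begin{lemma}\label{exch}
Under \eqref{zeroinf}, every bounded exchangeable function $Z$ is $P$-almost surely constant.
\end{lemma}

\pf Let $\mathcal M_0$ be the von Neumann algebra generated by the operators $a^+(f)a(g)$, $f,g\in H$. It contains $\pi_\Lambda(A)$ for every gauge invariant $A$, hence it contains $\widehat Z$. Since $Z$ is exchangeable, $\widehat Z$ commutes with $a^+(f)a(g)$ for $f,g\in H_{\Lambda_m}$, and by continuity for all $f,g$. So $\widehat Z$ is central in $\mathcal M_0$. We must show that $\widehat Z\Omega\in\C\Omega$.

Let $K$ be a projection. For $u\in H_+$ and $v\in H_-$, the operator $a^+(v)a(u)=c(\bar v)b(u)$ annihilates $\Omega$, hence also $\widehat Z\Omega$. By \eqref{neutral}, the only vectors of $\FF_0$ annihilated by all these operators are the multiples of $\Omega$.

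Let $\tr K(1-K)=\infty$. We show that $\mathcal M_0$ is a factor. We use the theorem of Powers and St\o rmer \cite{PS}: if $\sqrt K-\sqrt{K'}$ and $\sqrt{1-K}-\sqrt{1-K'}$ are Hilbert--Schmidt, then the two representations are quasi-equivalent. Apply the Weyl--von Neumann theorem to $\arcsin\sqrt K$, and recall that Lipschitz functions preserve Hilbert--Schmidt perturbations. This allows us to replace $K$ by a diagonal operator with eigenvalues $\kappa_j\in(0,1)$ and $\sum\kappa_j(1-\kappa_j)=\infty$. The vacuum is then a faithful product state on an infinite tensor product of $2\times2$ matrix algebras.

Let $V$ be central in $\mathcal M_0$, and let $V_m$ be its conditional expectation onto the first $m$ factors. It is gauge invariant and commutes with the gauge invariant matrices. Hence it is a function $v_m$ of the number of particles in the first $m$ modes. For $l>m$, the number $v_m(k)$ is the mean of $v_l(k+\varepsilon_{m+1}+\dots+\varepsilon_l)$, where the $\varepsilon_j$ are independent Bernoulli variables with parameters $\kappa_j$.

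The law of this sum is unimodal, and its largest atom tends to $0$ as $l\to\infty$. So its total variation distance from its shift by $1$ tends to $0$. Since $|v_l|\le\|V\|$, each $v_m$ is constant. Finally, $V_m\Omega\to V\Omega$, and faithfulness shows that $V$ is a scalar.\eop

\begin{theorem}\label{dich}
Assume \eqref{zeroinf}. Then either $P$ is rigid, or $\bigcup_mI_{\Lambda_m}(\gamma)=\Z$ almost surely. If $P$ is mobile and not rigid, then it is tolerant.
\end{theorem}

\pf Fix Borel versions of the $S_{\Lambda_m}$. Let $I(\gamma)$ be the set of integers which belong to $I_{\Lambda_m}(\gamma)$ for infinitely many $m$. By Lemma~\ref{mono}, $I=\bigcup_mI_{\Lambda_m}$ almost surely. Whenever $\gamma$ and $\gamma'$ agree outside $\Lambda_m$, we have
\begin{equation}\label{shift}
I(\gamma')=I(\gamma)-\big(N_{\Lambda_m}(\gamma')-N_{\Lambda_m}(\gamma)\big).
\end{equation}
The indicator of $\{k\in I\}$ is exchangeable for each $k$. By Lemma~\ref{exch}, $I(\gamma)$ is almost surely a fixed set $I\ni0$.

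Suppose that $P$ is not rigid. For some $m$, the set $S_{\Lambda_m}(\eta)$ contains two consecutive integers with positive probability. Sample $\gamma$ and $\gamma'$ independently given a common configuration outside $\Lambda_m$. Both have law $P$, and $N_{\Lambda_m}(\gamma')=N_{\Lambda_m}(\gamma)+1$ with positive probability. By \eqref{shift}, $I=I-1$, so $I=\Z$. The last statement now follows from Lemma~\ref{mono}, with $\Lambda'=\Lambda_m$ and $m\to\infty$.\eop

\section{The Fock space decomposition for a determinantal process}

We first compute the distance from a local excitation of the vacuum to the range of $\U$. Write $R_\eta=\sum_k|\psi_k\ra\la\psi_k|$, where the $\psi_k$ are the nonzero vectors $\sqrt{p_J}\,\varphi_J$. They are orthogonal, and each has a definite number of particles. For $A\in B(\F_\Lambda)$, put
$$h_\eta=\sum_k(A\psi_k)\overline{\psi_k},\qquad s_\eta=\sum_k|A\psi_k|^2.$$
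For a trace class operator $Y$, define $\diag Y\in L^1(\lambda_\Lambda)$ by $\tr(FY)=\int F\diag Y\,d\lambda_\Lambda$. Then $r_\eta$, $h_\eta$, and $s_\eta$ are the diagonals of $R_\eta$, $AR_\eta$, and $AR_\eta A^*$. In particular, they have jointly measurable versions. We use the convention $0/0=0$.

\begin{lemma}\label{dist}
The orthogonal projection of $\pi_\Lambda(A)\Omega$ onto the range of $\U$ is $\U\Phi_A$, where $\Phi_A(\gamma)=h_\eta(\xi)/r_\eta(\xi)$. The vector $\pi_\Lambda(A)\Omega$ lies in this range if and only if, for almost every $\eta$ and $\lambda_\Lambda$-almost every $\xi$,
\begin{equation}\label{prop}
\big((A\psi_k)(\xi)\big)_k\ \text{ is a scalar multiple of }\ \big(\psi_k(\xi)\big)_k.
\end{equation}
\end{lemma}

\pf The Cauchy--Schwarz inequality gives $|h_\eta|^2\le r_\eta s_\eta$, so $\Ph_A\in L^2(P)$ with $\Ph_A=h_\eta/r_\eta$. For bounded $F=F_1(\xi)F_2(\eta)$, formula \eqref{R} gives
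$$\la\U F,\pi_\Lambda(A)\Omega\ra=\Ex\Big[\overline{F_2(\eta)}\int\overline{F_1}\,h_\eta\,d\lambda_\Lambda\Big]=\Ex\big[\overline F\Phi_A\big].$$
Such products are total in $L^2(P)$, which proves the first statement. By \eqref{R} again,
$$\|\pi_\Lambda(A)\Omega\|^2-\|\Phi_A\|^2=\Ex\int\Big(s_\eta-\frac{|h_\eta|^2}{r_\eta}\Big)\,d\lambda_\Lambda .$$
The integrand is nonnegative, and it vanishes exactly when \eqref{prop} holds.\eop

\begin{theorem}\label{crp}
{\rm(i)} The measure $P_K$ has the CRP if and only if it is mobile and $|S_\Lambda(\eta)|\le2$ almost surely for every bounded $\Lambda$.

{\rm(ii)} Under \eqref{zeroinf}, $P_K$ has the CRP if and only if it is mobile and rigid. In this case $K$ is a projection.
\end{theorem}

\pf By \eqref{mix}, $|S_\Lambda(\eta)|\le2$ if and only if, for each $n$, at most one $\psi_k$ has $n$ particles.

Suppose that the conditions in (i) hold, and let $A$ be gauge invariant. If $n\notin S_\Lambda(\eta)$, all $A\psi_k$ vanish on $n$-point sets. If $n\in S_\Lambda(\eta)$, let $\psi_k$ be the unique $n$-particle vector. For $l\ne k$, both $\psi_l$ and $A\psi_l$ vanish on $n$-point sets. By mobility, $\psi_k$ is nonzero almost everywhere on them. Thus \eqref{prop} holds. The vectors $\pi_\Lambda(A)\Omega$ are dense in $\FF_0$, so $\U$ is onto.

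Conversely, assume the CRP. Fix an orthonormal basis in each $n$-particle subspace of $\F_\Lambda$. For almost every $\eta$, condition \eqref{prop} holds for all of the countably many operators $A=|e\ra\la e'|$, where $e$ and $e'$ belong to the same basis.

Let $n\in S_\Lambda(\eta)$. Choose an $n$-particle basis vector $e'$ such that $v:=(\la e',\psi_k\ra)_k\ne0$. For almost every $n$-point set $\xi$, there is a basis vector $e$ with $e(\xi)\ne0$. By \eqref{prop}, the nonzero sequence $e(\xi)v$ is a multiple of $(\psi_k(\xi))_k$. Hence $(\psi_k(\xi))_k$ is a nonzero multiple of $v$. This gives $r_\eta(\xi)>0$, which is mobility. It also shows that all $n$-particle vectors $\psi_k$ are proportional. They are orthogonal, so there is only one. This proves (i).

If $|S_\Lambda|\le2$ for all $\Lambda$, the increasing union $\bigcup_mI_{\Lambda_m}$ has at most two elements. Under \eqref{zeroinf}, Theorem~\ref{dich} then gives rigidity. Together with Lemma~\ref{proj}, this proves (ii).\eop

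\begin{remark}\rm
The value $2$ in (i) does occur. Take $K=\frac12|\varphi\ra\la\varphi|$, where $\varphi$ is a unit vector with no zeros. Mobility cannot be dropped from (ii): on a finite set, a projection is always rigid, and it has the CRP exactly when all Pl\"ucker coordinates of its range are nonzero.
\end{remark}

We now describe the multiple integrals. Let $K$ be a projection with the CRP. Then $C_\eta$ is a projection of rank $N_\Lambda(\gamma)$, and $R_\eta=|\psi_\eta\ra\la\psi_\eta|$, where $\psi_\eta$ is the exterior product of an orthonormal basis of $\ran C_\eta$. Almost surely $\psi_\eta(\xi)\ne0$. Hence $\ran C_\eta$ has a unique Lagrange basis $(\ell_x)_{x\in\xi}$, with $\ell_x(y)=\delta_{xy}$ for $x,y\in\xi$.

\begin{theorem}\label{minors}
Let $K$ be a projection with the CRP. For $f,g\in H$, put $\T(f,g)=\U^{-1}\big(a^+(f)a(g)\Omega\big)$. Then $\|\T(f,g)\|\le\|f\|\,\|g\|$, and
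\begin{equation}\label{first}
\T(f,g)=\sum_{x\in\gamma\cap\Lambda}f(x)\,\la g,\ell_x\ra,\qquad f,g\in H_\Lambda.
\end{equation}
For all $f_i,g_j\in H$,
\begin{equation}\label{det}
\U^{-1}\big(a^+(f_1)\dotsm a^+(f_n)a(g_n)\dotsm a(g_1)\Omega\big)=\det[\T(f_i,g_j)]_{i,j=1}^n .
\end{equation}
Consequently, let $(u_i)$ and $(v_j)$ be orthonormal bases of $\ker K$ and $\ran K$. Then the constant $1$ and the finite minors of the random matrix $[\T(u_i,v_j)]$ form an orthonormal basis of $L^2(\Gamma;P)$. The minors of order $n$ span the $n$th summand of \eqref{neutral}.
\end{theorem}

\pf The bound follows from $\|a(f)\|=\|f\|$. By Lemma~\ref{dist}, for gauge invariant $A$,
$$\U^{-1}\big(\pi_\Lambda(A)\Omega\big)=(A\psi_\eta)(\xi)/\psi_\eta(\xi).$$
Let $f_i,g_i\in H_\Lambda$ and $D=\sum_{i=1}^nt_i|f_i\ra\la g_i|$. Let $\F(1+D)$ act on exterior products by applying $1+D$ to each factor. This is a polynomial in the $t_i$, and its coefficient of $t_1\dotsm t_n$ is $a^+(f_1)\dotsm a^+(f_n)a(g_n)\dotsm a(g_1)$. Since $\psi_\eta$ is a multiple of $\bigwedge_{x\in\xi}\ell_x$, we get
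\begin{align*}
\frac{(\F(1+D)\psi_\eta)(\xi)}{\psi_\eta(\xi)}&=\det\Big[\delta_{xy}+\sum_it_if_i(y)\la g_i,\ell_x\ra\Big]_{x,y\in\xi}\\
&=\det\Big[\delta_{ij}+t_j\sum_{x\in\xi}f_i(x)\la g_j,\ell_x\ra\Big]_{i,j=1}^n .
\end{align*}
Comparing coefficients gives \eqref{first}, and \eqref{det} for functions with bounded support. In general, approximate $f_i$ and $g_j$ in $H$ by such functions. The left-hand side of \eqref{det} converges in $L^2(P)$, and the right-hand side converges in probability.

Finally, $a^+(u_i)=b^+(u_i)$ and $a(v_j)=c^+(\bar v_j)$. So the images of the minors under $\U$ are, up to sign, the standard orthonormal basis of \eqref{neutral}.\eop

For finite orthogonal polynomial ensembles, \eqref{det} contains the Giambelli formula for Schur functions. Its role for point processes was studied in \cite{BOS}.

Without mobility, rigidity still has an exact meaning in the Fock space. Let $\mathcal D$ be the von Neumann algebra of all operators $\widehat F$ with bounded $F$.

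\begin{theorem}\label{masa}
For any $K$, the following are equivalent:

{\rm(a)} $P_K$ is rigid;

{\rm(b)} $\mathcal D$ is maximal abelian in $B(\FF)$;

{\rm(c)} $Q=\widehat q$ for a Borel function $q:\Gamma\to\Z$.
\end{theorem}

\pf (a)$\Rightarrow$(b). By rigidity, $R_\eta=|\psi_\eta\ra\la\psi_\eta|$. We may choose $\psi_\eta$ measurably, by normalizing the first nonzero vector $R_\eta e_j$, where $(e_j)$ is an orthonormal basis of $\F_\Lambda$. Let $\FF^\Lambda$ be the closed span of the vectors $\pi_\Lambda(A)\widehat G\Omega$, with $A$ and $G$ as in \eqref{R}. This subspace reduces $\mathcal D$. By \eqref{R}, the map
$$\pi_\Lambda(A)\widehat G\Omega\mapsto G(\eta)(A\psi_\eta)(\xi)$$
is an isometry of $\FF^\Lambda$ into $L^2(\lambda_\Lambda(d\xi)P(d\eta))$. Taking $A=|e_i\ra\la e_j|$ shows that it is onto. It carries $\mathcal D$ to the algebra of all multiplication operators, which is maximal abelian.

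Let $p_m$ be the projection onto $\FF^{\Lambda_m}$. Then $p_m\mathcal D'p_m$ is abelian, and $p_m\to1$ strongly. Hence $\mathcal D'$ is abelian, and $\mathcal D'=\mathcal D$.

(b)$\Rightarrow$(c). The spectral projections of $Q$ commute with $\mathcal D$, so they belong to it.

(c)$\Rightarrow$(a). Suppose that $P$ is not rigid. Then there are $\Lambda$, $n$, an $n$-particle unit vector $e'\in\F_\Lambda$, and a set $W$ of positive probability such that, for $\eta\in W$,
$$n+1\in S_\Lambda(\eta),\qquad \la e',R_\eta e'\ra>0.$$
Let $e$ be an $(n+1)$-particle unit vector which is nonzero almost everywhere on $(n+1)$-point sets. The vector $\pi_\Lambda(|e\ra\la e'|)\Omega$ belongs to $\FF_1$. By \eqref{R}, its spectral measure for $E$ is
$$\la e',R_\eta e'\ra\,|e(\xi)|^2\,\lambda_\Lambda(d\xi)P(d\eta).$$
The restriction of $P$ to $\{\eta\in W,\ |\xi|=n+1\}$ is nonzero and absolutely continuous with respect to this measure. But (c) implies that $P$ is carried by $\{q=0\}$ and this measure by $\{q=1\}$, a contradiction.\eop

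\begin{corollary}\label{index}
Let $K$ be a projection.

{\rm(i)} If $K'$ is a locally trace class projection and $K-K'$ is Hilbert--Schmidt, then $P_K$ is rigid if and only if $P_{K'}$ is rigid.

{\rm(ii)} Let $u$ be multiplication by a function of modulus one such that $[u,K]$ is Hilbert--Schmidt. If the Fredholm operator $KuK$ in $\ran K$ has nonzero index, then $P_K$ is not rigid.
\end{corollary}

\pf (i) By \cite{PS}, the two irreducible representations are unitarily equivalent. The equivalence intertwines the maps $\pi_\Lambda$, hence the algebras $\mathcal D$. Apply Theorem~\ref{masa}.

(ii) By the implementation and index theorems for such $u$ \cite{CHO,CR}, there is a unitary $V$ in $\FF$ with $Va(f)V^*=a(uf)$, and $V\FF_0=\FF_q$, where $|q|$ is the absolute value of the index. In $\F_\Lambda$, the same automorphism is implemented by multiplication by $\prod_{x\in\xi}u(x)$. Therefore $V\in\mathcal D'$. Since $V$ does not commute with $Q$, condition (c) of Theorem~\ref{masa} fails.\eop

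\section{Analytic kernels and the processes of random matrix theory}

In this section, $X$ is a connected real-analytic manifold of positive dimension, and $\sigma$ has a positive continuous density in local coordinates. We call $K$ analytic if it has a kernel $K(x,y)$ which is real-analytic on $X\times X$.

\begin{lemma}\label{mobile} If $K$ is analytic, then $P_K$ is mobile.\end{lemma}

\pf By Lemma~\ref{mono}, it suffices to consider bounded connected open sets $\Lambda$. We show that, almost surely, all eigenfunctions of $C_\eta$ with positive eigenvalue are real-analytic in $\Lambda$.

Cover $\Lambda$ by countably many coordinate balls $O$, each relatively compact in a larger coordinate ball $O'\subset\Lambda$ on which
$$|\partial_x^\alpha\partial_y^\alpha K(x,y)|\le L^{2|\alpha|+2}\,\alpha!^2,\qquad x,y\in O',$$
for all multi-indices $\alpha$. The constant $L$ depends on $O$. Let $\theta_\varepsilon$ be a standard mollifier, and let $\varepsilon\to0$ along a sequence. For small $\varepsilon$, the formula $D_{\alpha,\varepsilon}\varphi=\partial^\alpha(\theta_\varepsilon*\varphi)|_O$ defines a bounded operator from $H_\Lambda$ to $L^2(O;dx)$. Since $\Ex\,C_\eta=K_\Lambda$,
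\begin{align*}
\Ex\tr(D_{\alpha,\varepsilon}C_\eta D_{\alpha,\varepsilon}^*)&=\int_O\big((\theta_\varepsilon\otimes\theta_\varepsilon)*\partial_x^\alpha\partial_y^\alpha K\big)(x,x)\,dx\\
&\le|O|\,L^{2|\alpha|+2}\alpha!^2 .
\end{align*}
By Fatou's lemma, almost surely
$$\sum_\alpha(2L)^{-2|\alpha|}\,\alpha!^{-2}\liminf_{\varepsilon\to0}\tr(D_{\alpha,\varepsilon}C_\eta D_{\alpha,\varepsilon}^*)<\infty.$$
Let $\varphi$ be a unit eigenfunction with eigenvalue $\kappa>0$. Then $\kappa\|D_{\alpha,\varepsilon}\varphi\|^2$ is at most the trace above. By weak compactness, $\partial^\alpha\varphi\in L^2(O)$, and
$$\|\partial^\alpha\varphi\|_{L^2(O)}\le\operatorname{const}\cdot(2L)^{|\alpha|}\alpha!\qquad\text{for all }\alpha.$$
By the Sobolev inequality, $\varphi$ is real-analytic in $O$.

For $|J|=n$, the function $\det[\varphi_j(x_i)]_{j\in J,\,i\le n}$ is therefore real-analytic on the connected manifold $\Lambda^n$. It is not identically zero, so it is nonzero almost everywhere. The statement follows from \eqref{dens}.\eop

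\begin{theorem}\label{analytic}
Let $K$ be analytic and satisfy \eqref{zeroinf}. Then exactly one of the following holds.

{\rm(A)} The measure $P_K$ is number rigid and has the CRP. The operator $K$ is a projection, and Theorem~\ref{minors} gives an orthonormal basis of $L^2(\Gamma;P_K)$.

{\rm(B)} The measure $P_K$ does not have the CRP. For every bounded $\Lambda$, the conditional law of $\gamma\cap\Lambda$ given $\gamma\setminus\Lambda$ is almost surely equivalent to the Poisson measure with intensity $\sigma|_\Lambda$.
\end{theorem}

\pf Combine Lemma~\ref{mobile} with Theorems~\ref{dich}, \ref{crp}, and~\ref{minors}.\eop

For $\mathbf x\in X^k$, let $P^{\mathbf x}$ denote the reduced Palm measure of order $k$. For $k=0$ it is $P$.

\begin{corollary}\label{palm}
For every analytic $K$, the measure $P_K$ is quasi-invariant under compactly supported diffeomorphisms of $X$. Suppose also that $K$ has infinite rank and satisfies \eqref{zeroinf}, and let $k,l\ge0$. Then, for almost all $\mathbf x\in X^k$ and $\mathbf y\in X^l$, the following hold. In case {\rm(A)}, $P^{\mathbf x}$ and $P^{\mathbf y}$ are equivalent if $k=l$, and mutually singular otherwise. In case {\rm(B)}, they are always equivalent.
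\end{corollary}

\pf A diffeomorphism supported in $\Lambda$ preserves $\eta$, $N_\Lambda$, and the null sets of $\lambda_\Lambda$. So mobility gives quasi-invariance.

The correlation function $\rho_k$ is analytic and not identically zero, hence positive almost everywhere. By the definition of Palm measures, for almost every $\mathbf x\in\Lambda^k$,
$$\rho_k(\mathbf x)P^{\mathbf x}(d\xi,d\eta)=r_\eta(\xi\cup\{x_1,\dots,x_k\})\,\lambda_\Lambda(d\xi)P(d\eta).$$
By mobility and Fubini's theorem, this measure is equivalent to the restriction of $\lambda_\Lambda(d\xi)P(d\eta)$ to $\{|\xi|+k\in S_\Lambda(\eta)\}$. In case (A), these sets are disjoint for different $k$. In case (B), they have full measure.\eop

\begin{corollary}\label{classical}
The sine process on $\R$, the Airy process on $\R$, the Bessel processes on $(0,\infty)$, and the Ginibre process on $\C$ have the CRP.
\end{corollary}

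\pf Their kernels are analytic projection kernels. Number rigidity was proved in \cite{Gh} for the sine process, in \cite{B1} for the Airy and Bessel processes, and in \cite{GP} for the Ginibre process.\eop

Let us make this explicit for the sine kernel $K(x,y)=\frac{\sin\pi(x-y)}{\pi(x-y)}$. After the Fourier transform, \eqref{neutral} becomes
$$L^2(\Gamma;P)\cong\bigoplus_{n=0}^\infty\wedge^nL^2\big(\R\setminus[-\pi,\pi]\big)\otimes\wedge^nL^2\big([-\pi,\pi]\big).$$

Bufetov \cite{B3} computed the conditional law in an interval $\Lambda$. Its density is proportional to $\prod_{i<j}(x_i-x_j)^2\prod_iw_\eta(x_i)$, where
$$\frac{w_\eta(y)}{w_\eta(x)}=\lim_{M\to\infty}\prod_{s\in\eta,\ |s|\le M}\Big(\frac{y-s}{x-s}\Big)^2.$$
Since $K$ is real, complex conjugation shows that $C_\eta$ is real. So $\ell_x$ is a real-valued analytic function in the interior of $\Lambda$, with $\ell_x(x)=1$. By Cramer's rule, $\ell_x(y)^2=r_\eta((\xi\setminus\{x\})\cup\{y\})/r_\eta(\xi)$. Taking the analytic square root in this identity and using \eqref{first}, we obtain, for $f,g\in L^2(\R)$ with bounded support,
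$$\T(f,g)=\sum_{x\in\gamma}f(x)\int_\R\overline{g(y)}\,\lim_{M\to\infty}\prod_{s\in\gamma\setminus\{x\},\ |s|\le M}\frac{y-s}{x-s}\;dy .$$
Thus the first chaos of the sine process is given by Lagrange interpolation at its points. The higher chaoses are spanned by determinants of elements of the first.

\begin{remark}\rm
We close with two instances of case (B).

Let $K$ be translation invariant on $\R^d$, with a Fourier multiplier $\widehat k$ such that $0\le\widehat k\le1$ and $\int e^{\varepsilon|p|}\widehat k(p)\,dp<\infty$ for some $\varepsilon>0$. Then $K$ is analytic. Unless $\widehat k$ is an indicator function, $P_K$ is tolerant by Lemma~\ref{proj}. This includes multipliers which equal $1$ on a set of positive measure.

Let $K(z,w)=\pi^{-1}(1-z\bar w)^{-2}$ in the unit disc, and let $u(z)=z/|z|$. Then $|u(z)-u(w)|\le\operatorname{const}\cdot|1-z\bar w|$, and $|1-z\bar w|^{-2}$ is integrable over the bidisc. So $[u,K]$ is Hilbert--Schmidt. The operator $KuK$ is a weighted shift of index $-1$. By Corollary~\ref{index}, the Bergman process is not rigid, so it does not have the CRP. Theorem~\ref{analytic} then recovers its tolerance, first proved in \cite{HS}.
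\end{remark}

\end{document}
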